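\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks, linkcolor=red, citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Factor theorems with arbitrary coefficients]{Non-commutative factor theorems for higher rank lattices with arbitrary coefficients}
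\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a higher rank semisimple algebraic group $G$. Let $\Lambda=\Gamma/Z(\Gamma)$ act on a von Neumann algebra $\cN$ of any type, preserving a faithful normal state on its center. We describe all von Neumann algebras between $\cN\rtimes\Lambda$ and $(L^\infty(G/P)\ot\cN)\rtimes\Lambda$. They all come from parabolic subgroups if $\cN$ is a factor, or if the action on the center is ergodic and $G$ has no rank one factor. For real groups without rank one factors and actions that are ergodic on the center, we also classify the $\Lambda$-invariant subalgebras containing $\cN$. The case $\cN=\C$ proves a conjecture of Amrutam and Hartman.
\end{abstract}
\maketitle

\section{Introduction}

By Margulis' factor theorem \cite{Ma91}, the only measurable quotients of the action of a higher rank lattice on $G/P$ are the flag varieties $G/Q$. The intermediate factor theorems of \cite{NZ02,BS06,Le17} are relative versions of this fact, over an irreducible measure preserving action of the ambient group. Its operator algebraic version \cite{Ho21,BH23} identifies the algebras between $L(\Lambda)$ and $L^\infty(G/P)\rtimes\Lambda$, where $\Lambda$ is the lattice modulo its center. Amrutam, Jiang and Zhou \cite{AJZ26}, building on \cite{AJZ25}, combined the two by adding a coefficient algebra $\cN$. Their theorem requires the action on $\cN$ to preserve a trace, to extend to $G$, and to be ergodic for every simple factor of $G$.

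A second line of work concerns subalgebras that are only normalized by $\Lambda$. For real groups without rank one factors, Kalantar and Panagopoulos \cite{KP23} classified those inside $L(\Lambda)$. Amrutam and Hartman \cite{AH24} conjectured that every invariant subalgebra $\cM$ of $L^\infty(G/P)\rtimes\Lambda$ equals $L^\infty(G/Q)\rtimes K$ for a parabolic subgroup $Q$ and a normal subgroup $K\lhd\Lambda$. Zhou \cite{Zh26} proved this when $\cM$ meets $L(\Lambda)$ or $L^\infty(G/P)$ non-trivially, and left the remaining case open. Related results for weakly mixing trace-preserving actions appear in \cite{ADJS26}.

We use the setting of \cite{AJZ26}. Thus $G=G_1\times\dots\times G_d$, where $G_i=\mathbf G_i(k_i)$ for a local field $k_i$ and a connected, simply connected, isotropic, almost $k_i$-simple group $\mathbf G_i$, and $\sum_i\rk_{k_i}\mathbf G_i\ge2$. Fix a minimal parabolic subgroup $P=\prod_iP_i$. Write $p_i:G\to G_i$ for the projections and $\hat G_i=\prod_{j\ne i}G_j$. The lattice $\Gamma<G$ is irreducible, meaning that it projects densely to each $\hat G_i$, and $\Lambda=\Gamma/Z(\Gamma)$.

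Let $\sigma$ be an action of $\Lambda$ on a von Neumann algebra $\cN$ with center $\cZ$. Our standing assumption is that
\begin{center}
\emph{$\cZ$ has a $\Lambda$-invariant faithful normal state.}
\end{center}
This holds for every trace-preserving action and for every action on a factor. Put
\[
\cB=(L^\infty(G/P)\ot\cN)\rtimes\Lambda .
\]
For each $i$ we define a $G_i$-von Neumann algebra $\cZ_i\subset\cZ$, on which $\Gamma$ acts through $p_i$.
\begin{itemize}
\item If $G_i$ has rank at least two, then $\cZ_i=\cZ^\Lambda$, with the trivial action.
\item If $G_i$ has rank one, then $\cZ_i$ is the algebra of $G_i$-continuous elements \cite{BBHP22}, that is, of those $z\in\cZ$ with $\sigma_{\gamma_n}(z)\to z$ strongly whenever $p_i(\gamma_n)\to e$.
\end{itemize}

\begin{thm}\label{thm:main}
The map
\[
(\cA_1,\dots,\cA_d)\longmapsto(\cN\vee\cA_1\vee\dots\vee\cA_d)\rtimes\Lambda
\]
is a bijection from the tuples of $G_i$-invariant von Neumann algebras $\cZ_i\subset\cA_i\subset L^\infty(G_i/P_i)\ot\cZ_i$ onto the von Neumann algebras between $\cN\rtimes\Lambda$ and $\cB$. In particular, if $\cZ_i=\C$ for all $i$, then the intermediate algebras are exactly
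\[
(L^\infty(G/Q)\ot\cN)\rtimes\Lambda,\qquad P\le Q\le G .
\]
This is the case in each of the following situations:
\begin{enumerate}
\item[(a)] $\cN$ is a factor;
\item[(b)] $\Lambda$ acts ergodically on $\cZ$ and no $G_i$ has rank one;
\item[(c)] the action of $\Lambda$ on $\cZ$ is mixing.
\end{enumerate}
\end{thm}

By the Howe--Moore theorem, the actions considered in \cite[Theorem 1.1]{AJZ26} fall under (c). Theorem \ref{thm:main} needs no trace, no extension to $G$ and no ergodicity on $\cN$. The hypothesis on $G$ in (b) is optimal: if $G$ has a rank one factor, some ergodic measure preserving action has a non-parabolic intermediate algebra (Example \ref{ex:rankone}). The standing assumption cannot be omitted either (Example \ref{ex:infinite}). Extensions of $\Lambda$, including $\Gamma$ itself, are treated in Example \ref{ex:extension}.

Our second result no longer asks that the subalgebra contain the unitaries $u_\gamma$. We call a subalgebra of $\cB$ \emph{invariant} if they normalize it.

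\begin{thm}\label{thm:invariant}
Assume that $k_i=\mathbb R$ and $\rk_{\mathbb R}\mathbf G_i\ge2$ for all $i$, and that $\Lambda$ acts ergodically on $\cZ$. Let $\cN\subset\cM\subset\cB$ be an invariant von Neumann algebra. Then there are $P\le Q\le G$, subgroups $K\lhd L\le\Lambda$ with $[\Lambda:L]<\infty$, and an $L$-invariant projection $q\in\cZ$ with $\sum_{\gamma\in\Lambda/L}\sigma_\gamma(q)=1$, such that
\[
\cM=\bigoplus_{\gamma\in\Lambda/L}u_\gamma\big((L^\infty(G/Q)\ot q\cN)\rtimes K\big)u_\gamma^* .
\]
In particular, if all finite index subgroups of $\Lambda$ act ergodically on $\cZ$, then
\[
\cM=(L^\infty(G/Q)\ot\cN)\rtimes K\quad\text{with }K\lhd\Lambda .
\]
\end{thm}

Every connected center-free semisimple Lie group whose simple factors have rank at least two is such a group $G/Z(G)$. So the case $\cN=\C$ is the Amrutam--Hartman conjecture.

The proofs have three ingredients. The first is Marrakchi's weak relative Dixmier property \cite{Mk21}. Used in the manner of \cite{GK96,ILP98}, it reduces our questions to the relative commutant $\cN'\cap\cB$, where the action on $\cN$ is seen only through $\cZ$.

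The second is an averaging argument along singular one-parameter subgroups, modelled on the proofs of the factor theorems in \cite{Ma91,NZ02}. We show that the same averages that recover slices of the coefficient at the identity also destroy all the other Fourier coefficients. A comparable mechanism, based on Powers averaging, is used by Houdayer and Le Bars \cite{HL26} for C$^*$-algebras and products of rank one groups. Let $\E:\cB\to L^\infty(G/P)\ot\cN$ be the canonical conditional expectation.

\begin{thm}\label{thm:diagonal}
Let $\cN\subset\cM\subset\cB$ be an invariant von Neumann algebra. Let $\cA_i$ be the largest $G_i$-invariant subalgebra of $L^\infty(G_i/P_i)\ot\cZ_i$ contained in $\cM$. Then
\[
\E(\cM)=\cN\vee\cA_1\vee\dots\vee\cA_d\subset\cM .
\]
\end{thm}

This contains \cite[Theorem 1.3]{AJZ26}, and it extends \cite[Lemma 5.5]{AH24}, where $\cN=\C$. For commutative intermediate factors of product groups, a decomposition over the ergodic components of the factors was obtained by Creutz \cite{Cr17}. Theorems \ref{thm:main} and \ref{thm:diagonal} do not use the non-commutative Nevo--Zimmer theorem.

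The third ingredient, needed only for Theorem \ref{thm:invariant}, is character rigidity \cite{Pe14,BH21}. For tracial algebras, invariant subalgebras have been studied through the elements $\E_\cM(u_g)u_g^*$ and the character $g\mapsto\|\E_\cM(u_g)\|_2^2$; see \cite{CD20,DJ24}. Here there is no trace and, a priori, no expectation $\E_\cM$. We replace this character by a positive definite function built from transition amplitudes of states on the commutant $\cM'$.

Two questions remain open. For a rank one factor $G_i$, we do not know whether $\cZ_i\ne\C$ always produces a non-parabolic intermediate algebra. We also do not prove Theorem \ref{thm:invariant} for rank one or non-archimedean factors.

\subsection*{Conventions}
Preduals are separable, and ``weakly'' refers to the weak$^*$ topology. Put $B_i=G_i/P_i$, $B=G/P$ and $\hat B_i=\prod_{j\ne i}B_j$. Fix a quasi-invariant probability measure $\nu=\bigotimes_i\nu_i$ on $B$ with continuous Radon--Nikodym cocycle. Write $\cZ=L^\infty(X,\mu)$ with $\mu$ invariant, extend $\mu$ to a faithful normal state $\rho$ on $\cN$, and set $\varphi=(\nu\otimes\rho)\circ\E$. We write $\sigma_\gamma=\Ad u_\gamma$ on $\cB$, and $x_k=\E(xu_k^*)$ for the Fourier coefficients of $x\in\cB$. The group $\Gamma$ acts through $\Lambda$.

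\section{Proofs of the main results}

\subsection{Induced actions and singular directions}
We use the following standard facts from \cite[Chapters I and II]{Ma91}. Proper normal subgroups of $G_i$ are central. The group $G_i$ is generated by the unipotent radicals of any two opposite proper parabolic subgroups. The closed subgroups containing $P$ are the finitely many standard parabolic subgroups $Q$, so the $G$-invariant von Neumann subalgebras of $L^\infty(B)$ are the $L^\infty(G/Q)$. Finally, $Z(\Gamma)=\Gamma\cap Z(G)$.

The discrete group $\Gamma Z(G)\cap\hat G_i$ is normalized by a dense subgroup of $\hat G_i$, so it is normal and hence central. Thus all coordinates of a non-central element of $\Gamma$ are non-central. By \cite[Lemma 6.2]{BBHP22}, such elements have null fixed point sets in the non-trivial flag varieties. Therefore
\begin{equation}\label{eq:free}
\Lambda\text{ acts essentially freely on }G/Q\text{ for every }Q\neq G .
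\end{equation}

For a $\Gamma$-von Neumann algebra $\cA$, let $\Ind\cA$ be the algebra of $F\in L^\infty(G)\ot\cA$ with $F(h\gamma^{-1})=\sigma_\gamma(F(h))$. The group $G$ acts on it by $(gF)(h)=F(g^{-1}h)$. We have $\Ind\cZ=L^\infty(Y)$, where $Y=(G\times X)/\Gamma$ is the induced probability measure preserving $G$-space. The formula $F([h,x],c)=F(h)(x,h^{-1}c)$ identifies $\Ind L^\infty(X\times B)$ with $L^\infty(Y\times B)$, equipped with the diagonal action. Define
\[
\iota_i:L^\infty(B_i)\ot\cZ_i\to L^\infty(Y\times B),\qquad \iota_i(a)(h)=p_i(h)^{-1}a .
\]
This equivariant embedding sends $L^\infty(B_i)$ to the functions of the $i$-th coordinate of $B$. If $G_i$ has rank at least two, then $\iota_i(\cZ_i)=L^\infty(Y)^G$. If $G_i$ has rank one, then $\iota_i(\cZ_i)=L^\infty(Y)^{\hat G_i}$ by \cite[Theorems 5.5 and 5.6]{BBHP22}.

For $w\in\cB$ and $\eta\in C_c(G)$, define $w^\eta\in\Ind\cB$ by
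\[
w^\eta(h)=\sum_{\gamma\in\Gamma}\eta(h\gamma)\sigma_\gamma(w).
\]
The number of non-zero terms is bounded in terms of the support of $\eta$, and $gw^\eta=w^{g\eta}$.

\begin{lemma}\label{lem:continuous}
For $f\in L^\infty(X\times B)$, the function $f^\eta$ is represented by a continuous map $c\mapsto f^\eta(\cdot,c)$ from $B$ to $L^2(Y)$.
\end{lemma}
\begin{proof}
For every $c\in B$, the formula
\[
f^\eta([h,x],c)=\sum_{\gamma\in\Gamma}\eta(h\gamma)f(\gamma^{-1}x,(h\gamma)^{-1}c)
\]
defines an element of $L^\infty(Y)$, because $h\mapsto h^{-1}c$ is non-singular. We have $f^\eta(y,gc)=f^{g^{-1}\eta}(g^{-1}y,c)$. The right side depends continuously on $g$ in $L^2(Y)$, since $\eta$ is uniformly continuous and the Koopman representation is strongly continuous.
\end{proof}

Let $\alpha$ be a simple root of $G_i$, and let $P_\alpha\supset P$ be the standard parabolic subgroup of $G$ attached to $\{\alpha\}$. Since the total rank is at least two, $P_\alpha\ne G$. Let $V_\alpha$ be its unipotent radical and $\overline V_\alpha$ the opposite one. Choose $s$ in the center of the standard Levi subgroup of $P_\alpha$, lying in the maximal split torus, such that conjugation by $s$ contracts $\overline V_\alpha$ and conjugation by $s^{-1}$ contracts $V_\alpha$. If $G_i$ has rank one, we take $s\in\hat G_i$.

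The map $(v,c')\mapsto vc'$ identifies $\overline V_\alpha\times P_\alpha/P$ with a conull open subset of $B$, preserving measure classes. Put $r(vc')=c'$. Note that $r(c)$ depends only on the $i$-th coordinate of $c$.

\begin{lemma}\label{lem:singular}
With this notation, the following hold.
\begin{enumerate}
\item[(i)] $s^nc\to r(c)$ for almost every $c\in B$.
\item[(ii)] $L^\infty(Y)^s=\iota_i(\cZ_i)$.
\item[(iii)] If $j\in\Lambda\setminus\{e\}$, then $s^{-n}gjg^{-1}s^n\to\infty$ in $G/Z(G)$ for almost every $g\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The element $s$ acts trivially on $P_\alpha/P$, so $s^nvc'=(s^nvs^{-n})c'\to c'$.

(ii) By Mautner's lemma, an $s$-invariant function is invariant under $V_\alpha$ and $\overline V_\alpha$. These groups generate $G$ if $G_i$ has rank at least two, and $\hat G_i$ otherwise. In both cases the group they generate contains $s$.

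(iii) Let $o$ be the base point of $G/P_\alpha$. Then $s^nz\to o$ locally uniformly on the dense open set $\overline V_\alpha o$. Suppose that $t\in G$ and that $t_n=s^{-n}ts^n$ converges to $t_\infty$ along a subsequence. Choose $z$ such that $z$ and $t_\infty z$ both lie in $\overline V_\alpha o$. Along that subsequence, $to=\lim ts^nz=\lim s^nt_nz=o$, so $t\in P_\alpha$. By \eqref{eq:free}, $gjg^{-1}\notin P_\alpha$ for almost every $g$. Since $Z(G)$ is finite, (iii) follows.
\end{proof}

\subsection{Reduction to the relative commutant}
We use the following theorem of Marrakchi \cite{Mk21}. If $\cN_0\subset\cB_0$ admits a faithful normal conditional expectation and $x\in\cB_0$, then the weakly closed convex hull of $\{uxu^*:u\in\mathcal U(\cN_0)\}$ meets $\cN_0'\cap\cB_0$. It applies to $\cN\subset\cB$, with the expectation $(\nu\otimes\id)\circ\E$.

\begin{lemma}\label{lem:dixmier}
Let $\cN_0\subset\cB_0$ be as above, let $\cV\subset\cB_0$ be a weakly closed $\cN_0$-bimodule, and let $T:\cB_0\to\cN_0$ be a normal $\cN_0$-bimodule map. If $T$ vanishes on $\cN_0'\cap\cV$, then it vanishes on $\cV$.
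\end{lemma}
\begin{proof}
Otherwise $T(\cV)$ is a non-zero two-sided ideal of $\cN_0$, so it contains a non-zero projection $p=T(x)$ with $x\in\cV$. Let $z$ be the central support of $p$. Choose partial isometries $v_j\in\cN_0$ with $v_j^*v_j\le p$ and $\sum_jv_jv_j^*=z$. The block diagonal sum $x'=\sum_jv_jxv_j^*$ belongs to $\cV$, and $T(x')=z$. Hence $T$ takes the value $z$ on the whole weakly closed convex hull of $\{ux'u^*:u\in\mathcal U(\cN_0)\}$. This hull meets $\cN_0'\cap\cV$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $\cZ_0$ be a von Neumann subalgebra of the center of $\cN_0$, let $(B_0,\nu_0)$ be a probability space, and let $\cZ_0\subset\cA\subset L^\infty(B_0)\ot\cZ_0$ be a von Neumann algebra. Put
\[
\cA^\perp=\{\omega\in L^\infty(B_0)\ot\cZ_0:(\nu_0\otimes\id)(\omega\cA)=0\}.
\]
Then $t\in L^\infty(B_0)\ot\cN_0$ belongs to $\cN_0\vee\cA$ if and only if $(\nu_0\otimes\id)(\omega t)=0$ for all $\omega\in\cA^\perp$.
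\end{lemma}
\begin{proof}
Fix a faithful normal state $\rho_0$ on $\cN_0$. Then $\cA^\perp$ is the kernel of the $\nu_0\otimes\rho_0$-preserving expectation of $L^\infty(B_0)\ot\cZ_0$ onto $\cA$. Hence the closed spans of $\cN_0\cA$ and $\cN_0\cA^\perp$ are orthogonal complements in $L^2(\nu_0\otimes\rho_0)$. The condition on $t$ says that $t$ is orthogonal to the second of them. The algebra $\cN_0\vee\cA$ is invariant under the modular group, so Takesaki's theorem on conditional expectations \cite[Theorem IX.4.2]{Ta03} gives the result.
\end{proof}

Let $w\in\cN'\cap\cB$. Then $aw_k=w_k\sigma_k(a)$ for all $a\in\cN$. Thus $w_e\in L^\infty(X\times B)$, and both $w_kw_k^*$ and $w_k^*w_k$ are central in $L^\infty(B)\ot\cN$. The square of each of these two elements equals their product, so they coincide. In summary,
\begin{equation}\label{eq:central}
w_kw_k^*=w_k^*w_k\in L^\infty(X\times B),\qquad \sum_{k\in\Lambda}w_kw_k^*=\E(ww^*)\le\|w\|^2 .
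\end{equation}

\subsection{Averaging and the intermediate factor theorem}
We first show that translation by $s$ removes the Fourier coefficients away from the identity.

\begin{proposition}\label{prop:decay}
Let $w\in\cN'\cap\cB$ with $\E(w)=0$, let $\eta\in C_c(G)$ and $\zeta\in L^\infty(Y)$. For $s$ as in Lemma \ref{lem:singular}, $s^{-n}(\zeta w^\eta)\to0$ weakly in $\Ind\cB$.
\end{proposition}
\begin{proof}
Put $m_j(b)=\int_X(w_jw_j^*)(x,b)\,d\mu(x)$. By \eqref{eq:central} we have $\sum_jm_j\le\|w\|^2$, and $m_e=0$. Fix $k\in\Lambda$ and a compact set $\Omega\subset G$ containing the support of $\eta$. Below, $C$ denotes constants depending only on $\Omega$. Each coset $g\Gamma$ meets $\Omega$ in at most $C$ points.

The $k$-th Fourier coefficient of $(s^{-n}w^\eta)(h)$ is
\[
a_n(h)=\sum_{\gamma\in\Gamma}\eta(s^nh\gamma)\sigma_\gamma(w_{\gamma^{-1}k\gamma}).
\]
The sequence in the statement is bounded, and $\zeta$ is a bounded $\cZ$-valued function on $G$. So it suffices to prove that $\int_\Omega\varphi(a_n(h)a_n(h)^*)\,dh\to0$ for all such $k$ and $\Omega$: every weak cluster point then has vanishing Fourier coefficients. By the Cauchy--Schwarz inequality and the invariance of $\mu$, this integral is at most $C\|\eta\|_\infty^2I_n$, where
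\[
I_n=\int_\Omega\sum_{\gamma\in\Gamma}1_\Omega(s^nh\gamma)\int_Bm_{\gamma^{-1}k\gamma}(\gamma^{-1}b)\,d\nu(b)\,dh .
\]
Substitute $g=s^nh\gamma$ and write $h_\gamma=s^{-n}g\gamma^{-1}$. As $G$ is unimodular,
\[
I_n=\int_\Omega\ \sum_{\gamma:\,h_\gamma\in\Omega}\ \int_Bm_{\gamma^{-1}k\gamma}(g^{-1}s^nh_\gamma b)\,d\nu(b)\,dg ,
\]
and the sum has at most $C$ terms.

Let $\Sigma\subset\Lambda$ be finite and put $t_\Sigma=\sum_{j\notin\Sigma}m_j$. We have $h_*\nu\le C\nu$ for $h\in\Omega$. Since $B$ is compact, the image of the Haar measure on $\Omega$ under $g\mapsto g^{-1}c$ is at most $C\nu$, uniformly in $c\in B$. Hence the terms with $\gamma^{-1}k\gamma\notin\Sigma$ contribute at most
\[
C\int_B\int_\Omega t_\Sigma(g^{-1}s^nb)\,dg\,d\nu(b)\le C\int_Bt_\Sigma\,d\nu .
\]
If a term has $\gamma^{-1}k\gamma=j\in\Sigma\setminus\{e\}$, then in $G/Z(G)$ we have
\[
s^{-n}gjg^{-1}s^n=h_\gamma kh_\gamma^{-1}\in\Omega k\Omega^{-1}.
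\]
By Lemma \ref{lem:singular}(iii), for almost every $g$ there are no such terms when $n$ is large. Dominated convergence gives $\limsup_nI_n\le C\int_Bt_\Sigma\,d\nu$, and this tends to $0$ as $\Sigma$ increases to $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:commutant}
Let $\cM$ and $\cA_i$ be as in Theorem \ref{thm:diagonal}, and put $\cA=\cZ\vee\cA_1\vee\dots\vee\cA_d$. Then $\E(\cN'\cap\cM)\subset\cA$.
\end{proposition}
\begin{proof}
Put $\widetilde\cA_i=\iota_i(\cA_i)$. The action of $G_i$ on $L^\infty(B_i)\ot\cZ_i$ is continuous, so $\iota_i(a)\in\Ind\cM$ if and only if $ga\in\cM$ for all $g\in G_i$. Thus
\begin{equation}\label{eq:Ai}
\widetilde\cA_i=\Ind\cM\cap\big(L^\infty(B_i)\ot\iota_i(\cZ_i)\big).
\end{equation}
Let $w\in\cN'\cap\cM$, $f=\E(w)$ and $F=f^\eta$ with $\eta\in C_c(G)$. We use the continuous version of $F$ from Lemma \ref{lem:continuous}. Every $G$-translate of $F$ has the same form.

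\smallskip
\noindent\emph{Step 1.} Let $\alpha$ be a simple root of $G_i$, with $s$ and $r$ as above, and put $F_\alpha(y,c)=F(y,r(c))$. We claim that
\begin{equation}\label{eq:Falpha}
F_\alpha\in L^\infty(Y)\vee\widetilde\cA_i .
\end{equation}
Let $\zeta\in L^\infty(Y)$. Since $\cZ\subset\cM$, the elements $s^{-n}(\zeta w^\eta)$ lie in $\Ind\cM$. By Proposition \ref{prop:decay}, applied to $w-f$, they differ by a weakly null sequence from the functions
\[
(y,c)\longmapsto\zeta(s^ny)F(s^ny,s^nc).
\]
By Lemmas \ref{lem:continuous} and \ref{lem:singular}(i), replacing $s^nc$ by $r(c)$ here causes an error that tends to $0$ in $L^2(Y\times B)$. Let $\E_i$ be the measure preserving expectation of $L^\infty(Y)$ onto $\iota_i(\cZ_i)$. By the mean ergodic theorem and Lemma \ref{lem:singular}(ii), the Ces\`aro means converge weakly to $(\id\otimes\E_i)(\zeta F_\alpha)$. By \eqref{eq:Ai}, this limit belongs to $\widetilde\cA_i$. For $\omega\in\widetilde\cA_i^{\,\perp}$ we therefore have
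\[
\E_i\big(\zeta\,(\nu_i\otimes\id)(\omega F_\alpha)\big)=(\nu_i\otimes\id)\big(\omega\,(\id\otimes\E_i)(\zeta F_\alpha)\big)=0 .
\]
As $\zeta$ is arbitrary, $(\nu_i\otimes\id)(\omega F_\alpha)=0$. Lemma \ref{lem:slice} gives \eqref{eq:Falpha}.

\smallskip
\noindent\emph{Step 2.} We claim that, for each $i$,
\begin{equation}\label{eq:Di}
F\in L^\infty(Y\times\hat B_i)\vee\widetilde\cA_i .
\end{equation}

Suppose that $G_i$ has rank one. Then $r(c)=(c_i,\hat o)$, where $\hat o$ is the base point of $\hat B_i$. Apply \eqref{eq:Falpha} to $g^{-1}F$ for $g\in\hat G_i$. The algebra $L^\infty(Y)\vee\widetilde\cA_i$ is $G$-invariant, so it contains the function $(y,c_i)\mapsto F(y,c_i,\hat c)$ for every $\hat c\in\hat B_i$. Now \eqref{eq:Di} follows from Lemma \ref{lem:slice} and Fubini's theorem.

Suppose that $G_i$ has rank at least two, and disintegrate $\cA_i$ over $\cZ_i=\cZ^\Lambda$. Almost every fiber is invariant under a countable dense subgroup of $G_i$, hence under $G_i$. So there is a partition of unity $(z_R)$ in $\cZ^\Lambda=L^\infty(Y)^G$, indexed by the groups $P_i\le R\le G_i$, such that
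\[
\cA_i=\bigoplus_RL^\infty(G_i/R)\ot z_R\cZ^\Lambda .
\]
Fix $R$, and let $\alpha$ be a simple root of $G_i$ with $P_\alpha\cap G_i\subset R$. By \eqref{eq:Falpha}, the function $z_RF_\alpha$ factors through $Y\times G/P_\alpha$. In the coordinates $c=vc'$, this says that $z_RF(\cdot,c')$ is almost everywhere independent of $c'\in P_\alpha/P$. By continuity it is constant on $P_\alpha/P$. Applying this to all translates of $F$, we see that $g\mapsto z_RF(\cdot,gP)$ is right $P_\alpha$-invariant. These groups $P_\alpha$, together with $P$, generate a group containing $R$. Hence $z_RF\in L^\infty(Y\times G_i/R\times\hat B_i)$. Summing over $R$ gives \eqref{eq:Di}.

\smallskip
\noindent\emph{Step 3.} Over $Y$, the algebra $L^\infty(Y)\vee\widetilde\cA_i$ is a measurable field of subalgebras $A_{i,y}\subset L^\infty(B_i)$. By \eqref{eq:Di}, for almost every $y$,
\[
F(y,\cdot)\in\bigcap_i\big(A_{i,y}\ot L^\infty(\hat B_i)\big)=A_{1,y}\ot\cdots\ot A_{d,y}.
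\]
Thus $F\in L^\infty(Y)\vee\widetilde\cA_1\vee\dots\vee\widetilde\cA_d\subset\Ind\cA$. Choose $\eta$ with $\eta(e)=1$ and with support so small that $F(h)=\eta(h)f$ for $h$ near $e$. It follows that $f\in\cA$.
\end{proof}

\subsection{Invariant subalgebras and characters}
In this subsection we assume the hypotheses of Theorem \ref{thm:invariant}. Then $\Lambda$ is an ICC group with property (T). Take $\nu$ invariant under a maximal compact subgroup. By \cite{Fu67}, there is a fully supported probability measure $\kappa$ on $\Lambda$ whose Poisson boundary is $(B,\nu)$. In particular, the Poisson transform is injective. Also, $B$ is metrically ergodic \cite[Theorem 2.7]{BF14}: every equivariant measurable map from $B$ to a separable isometric $\Lambda$-space is essentially constant. We need the following two results.

\begin{thm}[{\cite[Theorems A and C]{BH21}, \cite{Pe14}}]\label{thm:characters}
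Every normalized positive definite function $\chi$ on $\Lambda$ satisfying $\chi(g)=\sum_\gamma\kappa(\gamma)\chi(\gamma^{-1}g\gamma)$ for all $g$ is a character. Every extremal character of $\Lambda$ is either $\delta_e$ or the normalized trace of a finite dimensional representation.
\end{thm}

\begin{lemma}\label{lem:finite}
Every finite dimensional $\Lambda$-invariant subspace $\cR\subset\cN'\cap\cB$ is contained in $\cZ$.
\end{lemma}
\begin{proof}
The action on $\cR$ is isometric, so it preserves an inner product. Let $(t^l)_l$ be an orthonormal basis. Using \eqref{eq:central}, put $m_k(b)=\sum_l\int_X(t^l_kt^{l*}_k)(x,b)\,d\mu(x)$. This does not depend on the orthonormal basis. Hence $b\mapsto(m_k(b))_k$ is an equivariant map from $B$ to $\ell^1(\Lambda)$ with the conjugation action. It is constant by metric ergodicity, and its value is supported at $e$ because $\Lambda$ is ICC. Thus $\cR\subset L^\infty(X\times B)$. The map $b\mapsto\sum_lt^l(\cdot,b)\otimes\overline{t^l}\in L^2(X)\otimes\overline\cR$ is equivariant too, hence constant. So $\cR\subset\cZ$.
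\end{proof}

Let $\cN\subset\cM\subset\cB$ be invariant, and put $\hM=\cM\vee L(\Lambda)$. By Lemma \ref{lem:finite}, the center of $\hM$ lies in $\cZ^\Lambda=\C$, so $\hM$ is a factor. Represent $\hM$ in standard form on $L^2(\hM,\varphi)$, with modular conjugation $J$, and take commutants there. The automorphisms $\theta_g=\Ad u_g$ define an action of $\Lambda$ on $\cM'$ whose fixed point algebra is $\hM'=J\hM J$. The unitary $W_\gamma=u_\gamma Ju_\gamma J$ is the canonical implementation of $\sigma_\gamma$, and it normalizes $\cM$ and $\cM'$.

\begin{proposition}\label{prop:Phi}
If $\cM\not\subset L^\infty(B)\ot\cN$, then there is a faithful normal conditional expectation $\Phi:\cM'\to\hM'$ with $\Phi\circ\theta_g=\Phi$ for all $g\in\Lambda$.
\end{proposition}
\begin{proof}
For a unit vector $\xi\in L^2(\hM)$, let $\omega_\xi$ be its vector state on $\cM'$. Let $\omega_\xi^{1/2}$ be the representative of this state in the positive cone of $L^2(\cM')$. Define
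\[
\psi_\xi(g)=\big\langle\omega_{u_g\xi}^{1/2},\omega_\xi^{1/2}\big\rangle\in[0,1].
\]
Since $\omega_{u_g\xi}=\omega_\xi\circ\theta_g^{-1}$, this is a diagonal coefficient of the canonical implementation of $\theta$ on $L^2(\cM')$. In particular it is positive definite. Automorphisms of $\cM'$ preserve inner products of representatives in the cone, and $u_gW_\gamma=W_\gamma u_{\gamma^{-1}g\gamma}$. Therefore
\begin{equation}\label{eq:conj}
\psi_{W_\gamma\xi}(g)=\psi_\xi(\gamma^{-1}g\gamma).
\end{equation}

For a unitary $v\in\cM$ we have $\omega_{vu_g\xi}=\omega_{u_g\xi}$. The Araki--Powers--St{\o}rmer inequality \cite[Theorem IX.1.2]{Ta03} gives
\[
2-2\psi_\xi(g)\le\|\omega_{vu_g\xi}-\omega_\xi\|\le2\sqrt{1-|\langle vu_g\xi,\xi\rangle|^2}\le2-|\langle vu_g\xi,\xi\rangle|^2 .
\]
By the Russo--Dye theorem, it follows that
\begin{equation}\label{eq:lower}
\psi_\xi(g)\ge\tfrac12|\langle w\xi,\xi\rangle|^2\qquad\text{for all }w\in\cM u_g\text{ with }\|w\|\le1 .
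\end{equation}

By hypothesis, $\E(\cM u_g)\ne0$ for some $g\ne e$. Apply Lemma \ref{lem:dixmier} to $\cV=\cM u_g$ and the maps $x\mapsto(\nu\otimes\id)(f\E(x))$, $f\in L^\infty(B)$. We obtain a contraction $w\in\cN'\cap\cM u_g$ with $0\neq\E(w)\in L^\infty(X\times B)$. Multiplying $w$ by a contraction in $\cZ$, we may assume that the integral of $\E(w)$ over $X$ is a non-zero function on $B$. The Poisson transform is injective, so $\varphi(\sigma_\gamma(w))\ne0$ for some $\gamma$. After replacing $w$ and $g$ by their conjugates, we may assume that $\varphi(w)\ne0$.

Let $\xi$ be the canonical vector of $\varphi$. Then $\langle wW_\gamma\xi,W_\gamma\xi\rangle=\int\E(w)\,d(\mu\otimes\gamma_*\nu)$. Put $\psi_n=\sum_\gamma\kappa^{*n}(\gamma)\psi_{W_\gamma\xi}$. By \eqref{eq:lower}, Jensen's inequality and the stationarity of $\nu$,
\[
\psi_n(g)\ge\tfrac12|\varphi(w)|^2\qquad\text{for all }n .
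\]
Let $\chi$ be a pointwise cluster point of the Ces\`aro means of $(\psi_n)$. By \eqref{eq:conj} and Theorem \ref{thm:characters}, $\chi$ is a character. Moreover $0\le\chi\le1$ and $\chi(g)>0$, so $\chi\ne\delta_e$.

Let $\mathfrak m$ be the invariant mean on coefficients of unitary representations of $\Lambda$. For a diagonal coefficient, it is the squared norm of the invariant part of the vector. By property (T), $\Lambda$ has only countably many classes of finite dimensional irreducible representations. So Theorem \ref{thm:characters} shows that one of them occurs in $\chi$ with positive weight. Hence $\mathfrak m(\chi)\ge\mathfrak m(|\chi|^2)>0$.

Again by property (T), $\mathfrak m$ is evaluation at the Kazhdan projection in $C^*(\Lambda)$. It is therefore continuous for pointwise convergence of normalized positive definite functions. It is also affine and invariant under conjugation. We conclude that $\mathfrak m(\psi_\xi)=\mathfrak m(\chi)>0$. Thus $L^2(\cM')$ has a non-zero invariant vector, and $\cM'$ has a $\theta$-invariant normal state.

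The supports of such states lie in $\hM'$, and the set of these states is stable under conjugation by the unitaries of $\hM'$. The supremum of their supports is thus a non-zero central projection of the factor $\hM'$, so it equals $1$. The theorem of Kov\'acs and Sz\H{u}cs \cite{KS66} states that an action with a faithful family of invariant normal states admits an invariant faithful normal conditional expectation onto its fixed points. This gives $\Phi$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:diagonal}]
Let $\cA$ be as in Proposition \ref{prop:commutant}, and let $\omega\in\cA^\perp\subset L^\infty(B)\ot\cZ$. The map $T(x)=(\nu\otimes\id)(\omega\E(x))$ is a normal $\cN$-bimodule map from $\cB$ to $\cN$. It vanishes on $\cN'\cap\cM$ by Proposition \ref{prop:commutant}, and hence on $\cM$ by Lemma \ref{lem:dixmier}. Lemma \ref{lem:slice} gives $\E(\cM)\subset\cN\vee\cA$. Conversely, $\cN\vee\cA$ is contained in $\cM$ and is fixed pointwise by $\E$.
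\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cN\rtimes\Lambda\subset\cM\subset\cB$. For $x\in\cM$, all Fourier coefficients $\E(xu_k^*)$ lie in $\cD=\E(\cM)$. By Theorem \ref{thm:diagonal}, $\cD=\cN\vee\cA_1\vee\dots\vee\cA_d\subset\cM$. An element whose Fourier coefficients lie in an invariant von Neumann subalgebra $\cD$ belongs to $\cD\rtimes\Lambda$ \cite[Corollary 3.4]{Su20}. Hence $\cM=\cD\rtimes\Lambda$, and the map is surjective.

For injectivity, let $\cM$ be the image of an arbitrary tuple $(\cA_j)$. Compose $\E$ with integration over $\hat B_i$ and with the $\rho$-preserving expectation $\cN\to\cZ_i$. This normal map is the identity on $L^\infty(B_i)\ot\cZ_i$. It sends each product $aa_1\cdots a_du_k$, with $a\in\cN$ and $a_j\in\cA_j$, into $\cA_i$. Therefore $\cA_i=\cM\cap(L^\infty(B_i)\ot\cZ_i)$.

If $\cZ_i=\C$, then $\cA_i=L^\infty(G_i/Q_i)$ for some $P_i\le Q_i\le G_i$. Cases (a) and (b) are immediate from the definition of $\cZ_i$. In case (c) we have $\cZ^\Lambda=\C$. If $G_i$ has rank one, then $d\geq2$, and we can choose distinct $\gamma_n\in\Gamma$ with $p_i(\gamma_n)\to e$. For $z\in\cZ_i$ of mean zero, mixing gives $\|z\|_2^2=\lim_n\langle\sigma_{\gamma_n}(z),z\rangle=0$.
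\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariant}]
By Theorems \ref{thm:diagonal} and \ref{thm:main}, there are parabolic subgroups $P\le Q'\le Q$ such that
\[
\cD:=\E(\cM)=L^\infty(G/Q)\ot\cN\subset\cM,\qquad \hM=(L^\infty(G/Q')\ot\cN)\rtimes\Lambda .
\]
If $\cM=\cD$, take $q=1$, $L=\Lambda$ and $K=\{e\}$. Otherwise, let $\Phi$ be given by Proposition \ref{prop:Phi}. Let $\xi\in L^2(\hM)$ be the canonical vector of $\varphi$, and let $e_\cM\in\cM'$ be the projection onto $\overline{\cM\xi}$.

\smallskip
\noindent\emph{Step 1: $Q'=Q$.} Suppose not. Then the fiber measures of $G/Q'\to G/Q$ are non-atomic. By Rokhlin's skew product theorem, there are unitaries $f_n\in L^\infty(G/Q')$, $n\geq1$, such that $f_m^*f_n$ has zero conditional expectation on $L^\infty(G/Q)$ for $m\ne n$. For $x\in\cM$ and $m\neq n$ we get
\[
\varphi(f_m^*xf_n)=(\nu\otimes\rho)(f_m^*f_n\E(x))=0 .
\]
So the subspaces $\overline{\cM f_n\xi}$ are pairwise orthogonal. Since $f_n$ lies in the centralizer of $\varphi$, the projection onto $\overline{\cM f_n\xi}$ is $e_n=Jf_n^*J\,e_\cM\,Jf_nJ$, and
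\[
\langle\Phi(e_n)\xi,\xi\rangle=\langle\Phi(e_\cM)f_n^*\xi,f_n^*\xi\rangle=\langle\Phi(e_\cM)\xi,\xi\rangle>0 .
\]
This contradicts $\sum_n\Phi(e_n)\le1$. Thus $\hM=\cD\rtimes\Lambda$.

\smallskip
\noindent\emph{Step 2: there is a $\varphi$-preserving expectation $\E_\cM:\hM\to\cM$.} The modular group $\sigma^\varphi$ of $\hM$ preserves $\cD$ and $\cD'\cap\hM$, and $\sigma_t^\varphi(u_g)\in\cD u_g$. Moreover, $\varphi$ is a trace on $\cD'\cap\hM$. Indeed, if $Q\ne G$, this algebra is the center of $\cD$ by \eqref{eq:free}. If $Q=G$, then \eqref{eq:central} and the invariance of $\mu$ give $\varphi(w^*w)=\varphi(ww^*)$ for $w\in\cN'\cap\hM$. So $\sigma^\varphi$ fixes $\cD'\cap\hM$ pointwise.

Let $\cM_0\subset\cM$ be generated by $\cD$ and the spaces $\cM\cap(\cD'\cap\hM)u_g$, $g\in\Lambda$. By the above, $\cM_0$ is $\sigma^\varphi$-invariant. It is thus the range of a $\varphi$-preserving expectation $\E_0$. Suppose that the $\cD$-bimodule $\cV=\cM\cap\ker\E_0$ is non-zero. Then $\E(\cV u_g^*)\ne0$ for some $g$. Lemma \ref{lem:dixmier}, applied to $\cD\subset\hM$ and $T=\E$, gives a non-zero $w\in\cD'\cap\cV u_g^*$. But then $wu_g\in\cM_0\cap\ker\E_0=\{0\}$, which is absurd. Hence $\cV=0$ and $\cM=\cM_0$.

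\smallskip
\noindent\emph{Step 3: $\cR=\cM'\cap\hM$ is finite dimensional.} By Step 2, $e_\cM$ is the Jones projection of $\E_\cM$, so it commutes with $J$ and with $J\cM J$. It also commutes with $W_\gamma$, because $W_\gamma$ normalizes $\cM$ and preserves $\overline{\cD\xi}$. As $\Phi\circ\theta_\gamma=\Phi$, the element $\Phi(e_\cM)$ commutes with $J\cM J$ and with every $Ju_\gamma J$. So it is central in the factor $\hM'$, say $\Phi(e_\cM)=c$ with $c>0$.

For $a\in\hM$ we have $\Phi(Jae_\cM a^*J)=c\,Jaa^*J$. Therefore
\begin{equation}\label{eq:index}
c\|a\|^2\le\|ae_\cM a^*\|=\|\E_\cM(a^*a)\| .
\end{equation}
Let $z$ be a non-zero central projection of $\cM$. It commutes with $\hM'$, so $\Phi(z)$ is a scalar. Since $z\ge ze_\cM=JzJe_\cM$, we get $\Phi(z)\ge c\,JzJ$, and hence $\Phi(z)\ge c$. Thus the center of $\cM$ is finite dimensional. For a non-zero projection $p\in\cR$, the element $\E_\cM(p)$ is central in $\cM$ and has norm at least $c$ by \eqref{eq:index}. So $\varphi(p)$ is bounded below independently of $p$, and $\cR$ is finite dimensional.

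\smallskip
\noindent\emph{Step 4: conclusion.} By Lemma \ref{lem:finite}, $\cR\subset\cZ\subset\cM$, so $\cR$ is the center of $\cM$. By ergodicity, $\Lambda$ permutes the minimal projections of $\cR$ transitively. Let $q$ be one of them, let $L$ be its stabilizer, and put $K=\{g\in\Lambda:qu_g\in\cM\}$. For $g\in K$, the element $qu_g$ commutes with $q$, so $g\in L$. It follows that $K$ is a subgroup of $L$, and it is normal in $L$ because $\cM$ is invariant.

For $x\in\cM$ we have $\E_\cM(u_g)\sigma_g^{-1}(x)=x\E_\cM(u_g)$, so $\E_\cM(u_g)u_g^*\in\cR$. Hence $q\E_\cM(u_g)$ is a scalar multiple of $qu_g$. It equals $qu_g$ if $g\in K$, and it is $0$ otherwise. Since $\cM=\E_\cM(\cD\rtimes\Lambda)$, we obtain $q\cM=(q\cD)\rtimes K$. Conjugating by the $u_\gamma$ and summing over $\Lambda/L$ gives the stated formula. If $L$ acts ergodically on $\cZ$, then $q=1$ and $L=\Lambda$.
\end{proof}

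We end with three examples, in the general setting of Theorem \ref{thm:main}.

\begin{example}\label{ex:rankone}
Suppose that $G_i$ has rank one. It contains a cocompact lattice $\Delta$ \cite{Bo63,Lu91}, which we may enlarge to contain $Z(G_i)$. The group $\Delta$ is non-elementary hyperbolic, hence SQ-universal \cite{Ol95}. So some quotient $\Delta/\Delta_0$ contains $\mathbb F_2\times\mathbb Z^2$. This quotient is neither amenable nor hyperbolic, and in particular $\Delta_0$ is infinite.

Consider the $\Delta$-invariant algebra $A=L^\infty(B_i)^{\Delta_0}$. It differs from $L^\infty(B_i)$ because $\Delta_0$ is not central. It also differs from $\C$, by Margulis' classical argument. Indeed, the action of $\Delta$ on $B_i$ is amenable, so every compact metrizable $\Delta/\Delta_0$-space $W$ admits an equivariant map $B_i\to\mathrm{Prob}(W)$. If $A=\C$, all these maps are constant, and $\Delta/\Delta_0$ is amenable.

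Let $\cN=L^\infty(G_i/\Delta)$, with $\Gamma$ acting through $p_i$. This action factors through $\Lambda$, preserves a probability measure and is ergodic, and $\cZ_i=\cN$. Inducing $A$ from $\Delta$ to $G_i$ gives a $G_i$-invariant algebra $\cA_i$ strictly between $\cN$ and $L^\infty(B_i)\ot\cN$. By Theorem \ref{thm:main}, $\cA_i\rtimes\Lambda$ is an intermediate algebra that does not come from a parabolic subgroup.
\end{example}

\begin{example}\label{ex:infinite}
Let $\cN=\ell^\infty(\Lambda)$ with the translation action, which is ergodic and preserves an infinite measure. The inclusion $\cN\rtimes\Lambda\subset\cB$ is isomorphic to $\mathbb B(\ell^2\Lambda)\subset L^\infty(B)\ot\mathbb B(\ell^2\Lambda)$. So every von Neumann subalgebra of $L^\infty(B)$ gives an intermediate algebra, and Theorem \ref{thm:main} fails without the standing assumption.
\end{example}

\begin{example}\label{ex:extension}
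Let $H$ be a countable group with a surjection $H\to\Lambda$ with kernel $H_0$. For instance, one can take $H=\Gamma$. Let $H$ act on a tracial von Neumann algebra $(\cN,\tau)$, preserving $\tau$, and consider
\[
\cN\rtimes H\subset(L^\infty(B)\ot\cN)\rtimes H .
\]
For $g\in\Lambda$, let $v_g$ be the unitary attached to a lift of $g$. We use the usual stabilization trick. After tensoring with $\mathbb B(\ell^2\Lambda)$, the unitaries $\sum_{h\in\Lambda}v_{gh}v_h^*\otimes e_{gh,h}$ form a representation of $\Lambda$. They identify the amplified inclusion with the one in Theorem \ref{thm:main} for the coefficient algebra $(\cN\rtimes H_0)\ot\mathbb B(\ell^2\Lambda)$, whose center has an invariant faithful normal state. Amplification does not change the set of intermediate algebras, so Theorem \ref{thm:main} describes them all.

In particular, suppose that $\cN\rtimes H$ is a factor and that $G$ has no rank one factor. Then case (b) applies, and the intermediate algebras are the $(L^\infty(G/Q)\ot\cN)\rtimes H$. For example, if $n\ge3$ and $H=\mathbb Z^n\rtimes\mathrm{SL}_n(\mathbb Z)$, there are exactly $2^{n-1}$ von Neumann algebras between $L(H)$ and $L^\infty(\mathrm{SL}_n(\mathbb R)/P)\rtimes H$.
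\end{example}

\begin{thebibliography}{BBHP22}

\bibitem[ADJS26]{ADJS26} T. Amrutam, A. Dudko, Y. Jiang and A. Skalski, \emph{Invariant von Neumann subalgebras of crossed products and tensor products}, arXiv:2610.19023.

\bibitem[AH24]{AH24} T. Amrutam and Y. Hartman, \emph{Subalgebras, subgroups, and singularity}, Bull. Lond. Math. Soc. 56 (2024).

\bibitem[AJZ25]{AJZ25} T. Amrutam, Y. Jiang and S. Zhou, \emph{Non-commutative Intermediate Factor theorem associated with $W^*$-dynamics of product groups}, arXiv:2508.18978.

\bibitem[AJZ26]{AJZ26} T. Amrutam, Y. Jiang and S. Zhou, \emph{Non-commutative Factor theorem for tensor products of lattices in product groups}, arXiv:2601.09875.

\bibitem[BBHP22]{BBHP22} U. Bader, R. Boutonnet, C. Houdayer and J. Peterson, \emph{Charmenability of arithmetic groups of product type}, Invent. Math. 229 (2022).

\bibitem[BF14]{BF14} U. Bader and A. Furman, \emph{Boundaries, rigidity of representations, and Lyapunov exponents}, Proceedings of the ICM, Seoul, 2014.

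\bibitem[BS06]{BS06} U. Bader and Y. Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. 163 (2006).

\bibitem[Bo63]{Bo63} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem[BH21]{BH21} R. Boutonnet and C. Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. IH\'ES 133 (2021).

\bibitem[BH23]{BH23} R. Boutonnet and C. Houdayer, \emph{The noncommutative factor theorem for lattices in product groups}, J. \'Ec. polytech. Math. 10 (2023).

\bibitem[CD20]{CD20} I. Chifan and S. Das, \emph{Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces}, Math. Ann. 378 (2020).

\bibitem[Cr17]{Cr17} D. Creutz, \emph{Stabilizers of actions of lattices in products of groups}, Ergodic Theory Dynam. Systems 37 (2017).

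\bibitem[DJ24]{DJ24} A. Dudko and Y. Jiang, \emph{A character approach to the ISR property}, preprint, 2024.

\bibitem[Fu67]{Fu67} H. Furstenberg, \emph{Poisson boundaries and envelopes of discrete groups}, Bull. Amer. Math. Soc. 73 (1967).

\bibitem[GK96]{GK96} L. Ge and R. Kadison, \emph{On tensor products of von Neumann algebras}, Invent. Math. 123 (1996).

\bibitem[Ho21]{Ho21} C. Houdayer, \emph{Noncommutative ergodic theory of higher rank lattices}, Proceedings of the ICM 2022, arXiv:2110.07708.

\bibitem[HL26]{HL26} C. Houdayer and C. Le Bars, \emph{The noncommutative topological factor theorem for rank-one product lattices}, arXiv:2608.07421.

\bibitem[ILP98]{ILP98} M. Izumi, R. Longo and S. Popa, \emph{A Galois correspondence for compact groups of automorphisms of von Neumann algebras with a generalization to Kac algebras}, J. Funct. Anal. 155 (1998).

\bibitem[KP23]{KP23} M. Kalantar and N. Panagopoulos, \emph{On invariant subalgebras of group $C^*$ and von Neumann algebras}, Ergodic Theory Dynam. Systems 43 (2023).

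\bibitem[KS66]{KS66} I. Kov\'acs and J. Sz\H{u}cs, \emph{Ergodic type theorems in von Neumann algebras}, Acta Sci. Math. (Szeged) 27 (1966).

\bibitem[Le17]{Le17} A. Levit, \emph{The Nevo--Zimmer intermediate factor theorem over local fields}, Geom. Dedicata 186 (2017).

\bibitem[Lu91]{Lu91} A. Lubotzky, \emph{Lattices in rank one Lie groups over local fields}, Geom. Funct. Anal. 1 (1991).

\bibitem[Ma91]{Ma91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mk21]{Mk21} A. Marrakchi, \emph{On the weak relative Dixmier property}, Proc. Lond. Math. Soc. 122 (2021).

\bibitem[NZ02]{NZ02} A. Nevo and R. J. Zimmer, \emph{A generalization of the intermediate factors theorem}, J. Anal. Math. 86 (2002).

\bibitem[Ol95]{Ol95} A. Yu. Olshanskii, \emph{The SQ-universality of hyperbolic groups}, Sb. Math. 186 (1995).

\bibitem[Pe14]{Pe14} J. Peterson, \emph{Character rigidity for lattices in higher-rank groups}, preprint, 2014.

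\bibitem[Su20]{Su20} Y. Suzuki, \emph{Complete descriptions of intermediate operator algebras by intermediate extensions of dynamical systems}, Comm. Math. Phys. 375 (2020).

\bibitem[Ta03]{Ta03} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem[Zh26]{Zh26} S. Zhou, \emph{On invariant subalgebras of noncommutative Poisson boundaries for higher rank lattices}, arXiv:2607.02450.

\end{thebibliography}
\end{document}
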